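# The porous medium model does not jam: hydrodynamic limit with vacuum in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unperturbed porous medium model converges to the porous medium equation in every dimension and for every measurable initial profile, starting from product measures. Local equilibrium holds at each positive time. For arbitrary initial configurations we give a necessary and sufficient condition for the same conclusion, and we find the sharp density above which it always holds. The main step shows that the dynamics cannot create a non-ergodic region of macroscopic mass.

## 1. Introduction

### 1.1 The model

Fix integers $d\ge1$ and $m\ge2$. For $\eta\in\{0,1\}^{\mathbb T_N^d}$ and a set $A$ of sites, write $\eta[A]=\prod_{z\in A}\eta(z)$. A *window* is a set of $m+1$ consecutive sites on a line parallel to an axis. For a nearest-neighbour bond $b$, let $\eta^b$ be $\eta$ with the two values on $b$ exchanged, and put $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$. The porous medium model $(\eta_t)$ has generator $N^2L$, where
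$$Lf=\sum_b c_b\nabla_bf,\qquad c_b(\eta)=\sum_{\text{windows } I\supset b}\eta[I\setminus b].$$
We denote the law of $\eta_t$ by $\mu_t^N$. The initial laws are *associated with* a measurable profile $\rho_0:\mathbb T^d\to[0,1]$ if $N^{-d}\sum_z\phi(z/N)\eta_0(z)\to\int\phi\rho_0$ in probability for every continuous $\phi$.

Let $\rho_t$ be the solution of $\partial_t\rho=\Delta\rho^m$. This means the weakly continuous $[0,1]$-valued path such that
$$\langle\rho_t,\phi\rangle=\langle\rho_0,\phi\rangle+\int_0^t\langle\rho_s^m,\Delta\phi\rangle\,ds\qquad(\phi\in C^\infty(\mathbb T^d)).\tag{1}$$
It is classical that this path exists, is unique, and is continuous in $L^1$ [15]. Uniqueness holds because the $H^{-1}$ distance between two solutions is nonincreasing. Existence and continuity follow from smooth positive solutions by $L^1$ contraction.

### 1.2 Previous results

Gonçalves, Landim and Toninelli [9] proved convergence to (1) under two hypotheses. The profile $\rho_0$ is of class $C^{2+\epsilon}$ and bounded away from $0$ and $1$, and $\mu_0^N$ has relative entropy $o(N^d)$ with respect to the product measure with that profile. Their proofs are written for $m=2$. For general profiles they add a slow simple exclusion dynamics, which removes the blocked configurations. Related models are treated in [5, 14].

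Blondel, Cancès, Sasada and Simon [3] state local equilibrium for the unperturbed model with a profile that may vanish. They assume $d=1$, a product initial law, $\rho_0^{m-1}$ Lipschitz, and finitely many components of $\{\rho_0>0\}$. Their paper carries a notice that a missing step makes the proof fail. Blondel [2] later classified the stationary measures for $d=1$, $m=2$. To my knowledge, the statement of [3] has remained open, and [9] is the best proved hydrodynamic limit for the unperturbed model.

### 1.3 New results

Let $H$ be Shannon entropy, and put
$$S(a)=-a\log a-(1-a)\log(1-a),\qquad K=\{0,\dots,m-1\}^d,\qquad n=m^d,$$
$$\rho_c=1-\Big(\frac2{m+1}\Big)^d.$$
For a local function $\varphi$, let $\bar\varphi(a)$ be its mean under the Bernoulli product measure of density $a$, and let $\varphi_z(\eta)=\varphi(\eta(\cdot+z))$.

**Theorem 1.** *Let $d\ge1$ and $m\ge2$, and let $\mu_0^N$ be associated with a measurable $\rho_0:\mathbb T^d\to[0,1]$. Assume any one of the following.*

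* **(A)** *$\liminf_N N^{-d}H(\mu_0^N)\ge\int S(\rho_0)$.*
* **(B)** *$\rho_0\in\{0\}\cup(\rho_c,1]$ almost everywhere.*
* **(C)** *$d=1$, $\rho_0$ is lower semicontinuous, and each component of $\{\rho_0>0\}$ contains a point where $\rho_0>\rho_c$.*
* **(D)** *$\displaystyle\limsup_{\theta\downarrow0}\,\liminf_N\frac1\theta\int_0^\theta\mathbb E\Big[N^{-d}\sum_z\eta_s[K+z]\Big]ds\ge\int\rho_0^{\,n}$.*

*Then for every $t>0$, every local $\varphi$ and every continuous $\phi$,*
$$\lim_{N\to\infty}\mathbb E\Big|N^{-d}\sum_z\phi(z/N)\varphi_z(\eta_t)-\int\phi\,\bar\varphi(\rho_t)\Big|=0,\tag{2}$$
*and $N^{-d}H(\mu_t^N)\to\int S(\rho_t)$. Conversely, (2) for all $t>0$ implies (D).*

Condition (A) holds for all product measures whose parameters, viewed as step functions, converge to $\rho_0$ in $L^1$. It also holds under the hypotheses of [9]. Case (A) therefore proves the statement of [3], extends it to all dimensions, and removes all regularity assumptions on the profile.

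Cases (B) and (C) impose nothing on the microscopic structure of the initial configuration, which may be deterministic. Their threshold is sharp.

**Proposition 2.** *Suppose $\rho_0\le\rho_c$ and $\int\rho_0>0$. Then there are associated initial laws for which (2) fails at every time. If moreover $\rho_0$ depends only on $x_1$ and $\rho_0\ge1-(2/(m+1))^{d-1}$, the laws can be chosen so that no particle ever moves.*

The last two conditions are automatic when $d=1$. Consider then a nonconstant continuous profile on $\mathbb T$ with connected positivity set. The density follows (1) for *every* associated sequence of initial laws if and only if $\max\rho_0>(m-1)/(m+1)$.

We do not obtain a rate of convergence, and we leave open whether (C) extends to $d\ge2$.

### 1.4 Method

We do not use the relative entropy method, whose coefficients blow up at the free boundary. The proof has four steps.

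1. The macroscopic density splits as $u+w$ with $uw=0$. The *fluid* part $u$ is in local equilibrium, and a power of it lies in $H^1$. The *jammed* part $w$ has zero density of occupied translates of $K$. When $d\ge2$ it may still carry a current.
2. The fluid has maximal entropy, while the jammed phase has an entropy deficit.
3. Even after conditioning on macroscopic events, the entropy per site in a ball of radius $\epsilon$ decreases at rate at most $C\epsilon^{-2}$.
4. Hence, during a time of order $\epsilon^2$, the fluid can jam only where it oscillates at scale $\epsilon$. Such points have measure $o(\epsilon^2)$. Summing over time steps shows that the expected jammed mass cannot increase.

Several ingredients come from earlier work. Paths built from mobile clusters are used in [1, 9], and the Dirichlet form bound is from [10]. Two-phase descriptions of limits appear in [8, 4]. Localized entropy estimates go back to [11, 7]. Convergence of the specific entropy, and its link to local equilibrium, is due to Kosygina [12] for nondegenerate systems. Our mollification arguments are in the spirit of [6].

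## 2. Preliminaries

Constants $C$ may depend on $d$ and $m$. Sequences indexed by $N$ may be subsequences.

### 2.1 States

A *state* is a family $p=(p_A)$ of measurable functions $\mathbb T^d\to[0,1]$, indexed by the nonempty finite sets $A\subset\mathbb Z^d$. With the product of the weak $L^2$ topologies, states form a compact metrizable space $\mathcal X$. Every local function $\varphi$ is a unique linear combination of $1$ and the $\eta[A]$, and we define $p_\varphi$ by linearity.

A configuration defines the state $p^N_A(\eta)(x)=\eta[A+\lfloor Nx\rfloor]$. We write $\mu^N\Rightarrow\mathbf P$ if the law of $p^N$ under $\mu^N$ converges to $\mathbf P$. Integrals against $\mathbf P$ are written $\mathbf P[\cdot]$. Under any such limit, $p_{A+z}=p_A$ for all $z$, and $p_\varphi\ge0$ whenever $\varphi\ge0$.

With $R_i=\{0,e_i,\dots,(m-1)e_i\}$, define
$$r=p_{\{0\}},\qquad P_i=p_{R_i},\qquad q=p_K,\qquad u=q^{1/n},\qquad w=r-u.$$
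A time subscript on a function of the state, as in $r_t$, means evaluation at $p^N(\eta_t)$.

Fix a nonzero, smooth, radial, radially nonincreasing function $\Psi:\mathbb R^d\to[0,1]$ supported in the unit ball. Put
$$k_\epsilon=\epsilon^{-d}\,\Psi(\cdot/\epsilon)^2\Big/\!\int\Psi^2,\qquad f^\epsilon=k_\epsilon*f.$$
The map $p\mapsto p_A^\epsilon$ is continuous from $\mathcal X$ to $C^2(\mathbb T^d)$. We use the jointly measurable versions $p_A(x)=\limsup_jp_A^{1/j}(x)$.

### 2.2 Dirichlet form and conservation law

Put $\mathcal D_b(\mu)=\sum_\eta c_b(\nabla_b\sqrt\mu)^2$ and $\mathcal D=\sum_b\mathcal D_b$. Each $\mathcal D_b$ is convex and at most $2m$. By Cauchy–Schwarz, it does not increase when $\mu$ is replaced by its marginal $\mu_\Lambda$ on a set $\Lambda$ containing all windows through $b$.

The matrix $L$ is symmetric, and $(a-a')\log(a/a')\ge4(\sqrt a-\sqrt{a'})^2$. Hence $\frac d{dt}H(\mu_t^N)\ge2N^2\mathcal D(\mu_t^N)$. So the entropy is nondecreasing, and
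$$\int_0^\infty\mathcal D(\mu_t^N)\,dt\le N^{d-2}.\tag{3}$$

Let $R_{i,j}=\{0,e_i,\dots,me_i\}\setminus\{je_i\}$ and
$$h_i=\sum_{j=0}^{m-1}\eta[R_i-je_i]-\sum_{j=1}^{m-1}\eta[R_{i,j}-je_i].$$
Telescoping gives the gradient identity of [9, 3]:
$$c_{\{0,e_i\}}(\eta)\,(\eta(0)-\eta(e_i))=h_i(\eta)-h_i(\eta(\cdot+e_i)).$$
For smooth $\phi$, Dynkin's formula therefore reads
$$\langle r_t,\phi\rangle=\langle r_0,\phi\rangle+\int_0^t\sum_i\langle p^N_{h_i}(\eta_s),\partial_i^2\phi\rangle\,ds+o(1).\tag{4}$$
The martingale term has expected quadratic variation $O(N^{-d})$. Thus the supremum of the error over a bounded time interval tends to $0$ in $L^2$.

Set $F^\epsilon=\sum_i\partial_i^2p_{h_i}^\epsilon$, so that $|F^\epsilon|\le C\epsilon^{-2}$. Take $\phi=k_\epsilon(x-\cdot)$ in (4) and apply the ordinary chain rule to the right side without its error. For fixed $\epsilon$ and $f\in C^2(\mathbb R)$ we get, in the same sense and uniformly in $x$,
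$$f(r_t^\epsilon(x))=f(r_0^\epsilon(x))+\int_0^tf'(r_s^\epsilon(x))F_s^\epsilon(x)\,ds+o(1).\tag{5}$$

### 2.3 Routes

A finitely supported permutation $\sigma$ of $\mathbb Z^d$ acts on configurations by moving the content of $z$ to $\sigma z$. A *route* for $(A,\sigma)$ is a fixed sequence of bonds with the following property: whenever $\eta[A]=1$, the successive exchanges all have rate at least $1$ and transform $\eta$ into $\sigma\eta$.

Routes can be reversed. They are built from one basic move: if all sites of a window but one are known to be occupied, the content of the remaining site can be moved anywhere in that window.

**Lemma 3.**

1. *Let $A=K$ or $A=R_i$. A route of length at most $Cj$ slides $A$ to $A+je_i$, shifting the contents it passes by $-me_i$.*
2. *For $x,y\notin K$, the pair consisting of $K$ and the transposition $(x\ y)$ has a route whose length and spatial extent are at most $C(1+|x|+|y|)$.*
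3. *If $A\subset\{0,\dots,m\}^d$ omits fewer than $2^d$ sites, then some $(A,\sigma)$ with $\sigma A\supset K$ has a route.*

*Proof.* Part 1 repeats the basic move on each line through $A$ in direction $i$.

For part 2, we first ignore the length. Suppose $x,y\notin K$ are neighbours. Slide the cube, without touching $x$ or $y$, until it occupies the $m$ sites next to this pair on the line through the pair. This is clearly possible for $d=1$. For $d\ge2$, the forbidden positions of the cube form a box, whose complement is connected. Now exchange $x,y$ and slide back. When $d=1$, the sites $-1$ and $m$ can also be transposed: slide one step to the right, exchange $-1$ and $0$, and slide back.

These transpositions generate all finitely supported permutations of $K^c$. Combining them with slides, we get a route for every $(K,\sigma)$ such that $\sigma K$ is a translate of $K$.

To obtain linear length, let $o=-e_1$ and $K^*=K\cup\{o\}$. For each unit lattice vector $e$, fix a permutation of $K^*\cup(K^*+e)$ that translates $K^*$ by $e$. Using translates of these finitely many permutations, move $K^*$ along a shortest path towards $y$. Stop at the first position $K^*+z$ with $|y-z|_\infty\le m+1$. The content of $y$ has not moved. Transpose $o+z$ and $y$, which takes a bounded number of steps, and retrace the path. The net effect is $(o\ y)$. Finally, $(x\ y)=(o\ x)(o\ y)(o\ x)$ for distinct $o,x,y$.

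For part 3, call the omitted sites holes. Whenever a hole $x$ with $x_i<m$ is the only hole on its line in direction $i$, move it to $x_i=m$. The sum of the coordinates of the holes increases, so this procedure stops.

We claim that, at the end, if a hole $x$ has $x_i<m$ for all $i\in J$, then at least $2^{|J|}$ holes agree with $x$ in the coordinates outside $J$. Indeed, pick $i\in J$. There is a second hole on the line through $x$ in direction $i$. Induction with $J\setminus\{i\}$, applied to these two holes, gives two disjoint families. A hole in $K$ would thus force $2^d$ holes. ∎

Suppose $(A,\sigma)$ has a route of length $l$ that fits in the torus without wrapping around. Let $\sigma_z$ be the translate of $\sigma$ by $z$. Telescoping along the route and applying Cauchy–Schwarz gives
$$\sum_z\sum_\eta\eta[A+z]\big(\sqrt{\mu(\sigma_z\eta)}-\sqrt{\mu(\eta)}\big)^2\le l^2\mathcal D(\mu).$$
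For arbitrary functions $\Theta_z$, put $X_z=\eta[A+z]\Theta_z(\eta)$ and $Y_z=\eta[\sigma A+z]\Theta_z(\sigma_z^{-1}\eta)$. Then $E_\mu(X_z-Y_z)=\sum_\eta X_z(\eta)(\mu(\eta)-\mu(\sigma_z\eta))$. A second application of Cauchy–Schwarz yields
$$\Big|\sum_zE_\mu(X_z-Y_z)\Big|^2\le2l^2\mathcal D(\mu)\sum_zE_\mu(X_z^2+Y_z^2).\tag{6}$$

## 3. The two phases

Call a state *regular* if it has the following properties.

* **(R1)** $p_{h_i}=P_i$ for each $i$.
* **(R2)** $r\le\rho_c$ a.e. on $\{q=0\}$.
* **(R3)** $p_A=r^{|A|}$ a.e. on $\{q>0\}$, for every $A$.
* **(R4)** $\mathcal E:=\|\nabla\sqrt q\|_2^2+\sum_i\|\partial_i\sqrt{P_i}\|_2^2<\infty$.

For a regular state,
$$u=r\mathbf 1_{\{q>0\}},\qquad w=r\mathbf 1_{\{q=0\}},\qquad (q-r^n)^2=w^{2n},\qquad \|\nabla q\|_2^2+\sum_i\|\partial_iP_i\|_2^2\le4\mathcal E.$$

**Lemma 4.** *If $\mathcal D(\mu^N)\le MN^{d-2}$ and $\mu^N\Rightarrow\mathbf P$, then $\mathbf P$-almost every state is regular, and $\mathbf P[\mathcal E]\le CM$.*

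*Proof.* Let $\Theta$ be continuous on $\mathcal X\times\mathbb T^d$. Each permutation used below either moves $o(N^d)$ sites or is a slide in dimension one. Such a slide shifts an interval by $m$ sites and moves $m$ other sites. In both cases $p^N(\eta)$ changes by $o(1)$ in $\mathcal X$, uniformly in $\eta$ and $z$. Hence $\Theta(p^N(\eta),z/N)$ changes by $o(1)$.

*(R1) and (R2).* Apply (6) to a fixed route, with $\Theta_z=\Theta(p^N,z/N)$. In the limit, $\mathbf P[\int\Theta\,(p_A-p_{\sigma A})]=0$. Since $\Theta$ is arbitrary, $p_A=p_{\sigma A}$ almost surely.

The basic move now gives $p_{R_{i,j}}=P_i$, which proves (R1). Next, $p_A\le q$ for every $A$ as in Lemma 3(3). Summing over these sets $A$, we have
$$\sum_{z\in\{0,\dots,m\}^d}\eta(z)\le(m+1)^d-2^d+2^d\sum_A\eta[A].$$
Hence $r\le\rho_c+Cq$, which proves (R2).

*(R3).* Write $A=\{a_1,\dots,a_k\}$ and take $y_0,\dots,y_k$ with $|y_j|\le\epsilon N$. For all but a vanishing fraction of the choices, the sites $a_j+y_0$ and $y_j$, $1\le j\le k$, are distinct and lie outside $K$. Let $\sigma$ transpose $a_j+y_0$ with $y_j$ for each $j$. By Lemma 3(2), $(K,\sigma)$ has a route of length at most $C_A\epsilon N$ for large $N$.

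Apply (6) to $(K,\sigma)$ with $\Theta_z=\Theta(p^N,z/N)\,\eta[A+y_0+z]$. Average over each $y_j$ with weight $N^{-d}k_\epsilon(y_j/N)$ and let $N\to\infty$. This gives
$$\Big|\mathbf P\Big[\int\Theta\,q\,\big(p_A^\epsilon-(r^\epsilon)^k\big)\Big]\Big|\le C_A\,\epsilon\sqrt M\,\|\Theta\|_\infty.$$
Letting $\epsilon\to0$, we obtain $q(p_A-r^k)=0$ almost surely.

*(R4).* Let $A=K$ or $A=R_i$, and slide by $\lfloor aN\rfloor e_i$ with $a>0$ small. Put $f=p_A$ and $f_a=f(\cdot+ae_i)$. Then (6) gives
$$\Big|\mathbf P\Big[\int\Theta\,(f-f_a)\Big]\Big|^2\le CMa^2\,\mathbf P\Big[\int\Theta^2(f+f_a)\Big].$$
By density in $L^2(\mathbf P\otimes dx)$, this holds for bounded measurable $\Theta$. Take $\Theta=(f-f_a)/(f+f_a)$, with $0/0=0$. Then
$$\mathbf P\big[\|\sqrt f-\sqrt{f_a}\|_2^2\big]\le\mathbf P\Big[\int\frac{(f-f_a)^2}{f+f_a}\Big]\le CMa^2.$$
Divide by $a^2$ and let $a\to0$. Fatou's lemma and weak compactness of the difference quotients give $\mathbf P[\|\partial_i\sqrt f\|_2^2]\le CM$. ∎

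## 4. The entropy of the two phases

Let $V$ be a ball or the whole torus, and let $V_N=\{z:z/N\in V\}$.

**Lemma 5 (upper bound).** *If $\nu^N\Rightarrow\mathbf P$, then for every $A$,*
$$\limsup_NN^{-d}H(\nu^N_{V_N})\le\mathbf P\Big[\int_V\Big(S(r)-|A|^{-2}(p_A-r^{|A|})^2\Big)\Big].$$

*Proof.* Let $Q$ be a cube and $\Lambda=Q_N$. For a configuration on $\Lambda$, let $a$ be its density and let $a'=|\Lambda|^{-1}\sum_{z:A+z\subset\Lambda}\eta[A+z]$.

Under the Bernoulli measure of density $a$, each configuration of density $a$ has mass $e^{-|\Lambda|S(a)}$. Under this measure, $a'$ has mean $a^{|A|}+O(1/N)$, and changing one site changes $a'$ by at most $|A|/|\Lambda|$. The bounded differences inequality [13] bounds the probability of a deviation of size at least $\delta$ by $2\exp(-2\delta^2|\Lambda|/|A|^2)$. So the number of configurations with a given pair $(a,a')$ is at most
$$\exp\Big(|\Lambda|\big[S(a)-|A|^{-2}(a'-a^{|A|})^2+o(1)\big]\Big),$$
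uniformly in the pair. There are at most $(|\Lambda|+1)^2$ pairs. Conditioning on the pair gives
$$\limsup_NN^{-d}H(\nu^N_\Lambda)\le|Q|\,\mathbf P\Big[S(\langle r\rangle_Q)-|A|^{-2}\big(\langle p_A\rangle_Q-\langle r\rangle_Q^{|A|}\big)^2\Big],$$
where $\langle\cdot\rangle_Q$ is the average over $Q$. Cover $V$ by dyadic cubes, use subadditivity of entropy, and let the mesh tend to zero. ∎

The next bound is stated so that it survives conditioning on an event of positive probability.

**Lemma 6 (lower bound).** *Suppose $\mathcal D(\mu^N)\le MN^{d-2}$. Let $\nu^N\le C_0\mu^N$ be probability measures with $\nu^N\Rightarrow\mathbf P$. Then*
$$\liminf_NN^{-d}H(\nu^N_{V_N})\ge\mathbf P\Big[\int_VS(u)\Big].$$

*Proof.* The measure $\mathbf P$ is dominated by $C_0$ times a subsequential limit for $\mu^N$. It is therefore carried by regular states. We drop the superscript $N$.

Let $B=\{0,\dots,\ell-1\}^d$. Let $\mathcal C$ be the event that the adjacent box $B+\ell e_1$ contains an occupied translate of $K$. Define
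$$\varphi=\ell^{-d}\,\mathbf 1_{\mathcal C}\log\binom{\ell^d}{\sum_{z\in B}\eta(z)}.$$
Then $0\le\varphi\le1$, and $\bar\varphi(a)\to S(a)$ for each $a\in(0,1]$ as $\ell\to\infty$.

Let $\mu^{(z)}$ be the average of $\mu$ over all permutations of $B+z$, and let $\mathcal C_z$ be the translate of $\mathcal C$. Apply Lemma 3(2), and (6) with $\Theta_z=\pm1$, to each permutation of $B$ and each translate of $K$ in $B+\ell e_1$. This gives
$$\sum_z\Delta_z=O_\ell(N^{d-1}),\qquad\text{where }\Delta_z=\sum_{\eta\in\mathcal C_z}|\mu(\eta)-\mu^{(z)}(\eta)|.$$

Let $\pi_z(\eta)$ be any probability kernel for the configuration in $B+z$, given the configuration outside. Under $\mu^{(z)}$, condition on the outside and on the number $j$ of particles inside. The inside is then uniform, so $\binom{\ell^d}{j}\pi_z$ has conditional mean at most $1$. Since $(\log X)_+\le X$ and $\ell^d\varphi_z+\log\pi_z\le\ell^d$, we obtain
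$$E_\mu\big(\ell^d\varphi_z+\log\pi_z\big)_+\le1+\ell^d\Delta_z.\tag{7}$$

Fix a residue class of $z$ modulo $\ell\mathbb Z^d$. Order the disjoint boxes $B+z$ of this class that lie in $V_N$ and in a fixed fundamental domain. Take $\pi_z$ to be the conditional probability under $\mu$ given the earlier boxes. The chain rule gives $\log\mu_{V_N}(\eta)\le\sum_z\log\pi_z(\eta)$. Sum (7) over these boxes and average over the residue classes:
$$E_\mu\Big(\sum_{z\in V_N}\varphi_z+\log\mu_{V_N}\Big)_+\le\ell^{-d}N^d+o(N^d).$$
Since $\nu\le C_0\mu$, it follows that
$$H(\nu_{V_N})\ge-\log C_0-E_\nu\log\mu_{V_N}\ge E_\nu\sum_{z\in V_N}\varphi_z-C_0\ell^{-d}N^d-o(N^d).$$
By (R3), and because $p_\varphi\ge0$, the lower limit in the statement is at least
$$\mathbf P\Big[\int_{V\cap\{u>0\}}\bar\varphi(u)\Big]-C_0\ell^{-d}.$$
Let $\ell\to\infty$. ∎

## 5. A local entropy inequality under conditioning

Let $\psi:\mathbb T_N^d\to[0,1]$ change by at most $\lambda\le1$ across each bond. Put $\Lambda_a=\{\psi>a\}$ and
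$$H_\psi(\mu)=\int_0^1H(\mu_{\Lambda_a})\,2a\,da.$$

**Lemma 7.** *Take any initial law, times $s<t$, and sets $U,\tilde U$ of configurations with $\pi=\mathbb P(\eta_s\in U,\eta_t\in\tilde U)>0$. Let $\nu_s,\nu_t$ be the laws of $\eta_s,\eta_t$ conditioned on this event. Then*
$$H_\psi(\nu_t)\ge H_\psi(\nu_s)-C(t-s)N^2\lambda^2|\operatorname{supp}\psi|-4\log(1/\pi).$$

*Proof.* **A static estimate.** For a strictly positive probability $\mu$, put $Z_\mu(\eta)=\int_0^1\log\mu_{\Lambda_a}(\eta)\,2a\,da$. We claim that every bond satisfies
$$E_\mu\big[c_b(e^{\nabla_bZ_\mu/4}-1)\big]\le C\lambda^2.\tag{8}$$
The left side vanishes unless $b$ meets $\operatorname{supp}\psi$.

Let $\alpha$ and $\alpha'$ be the minimum and maximum of $\psi$ on the union of the windows through $b$. Put $\omega=\alpha'^2-\alpha^2$, so that $\omega\le1$ and $\omega\le C\lambda(\alpha+\lambda)$. Let $\mu^*$ be the marginal on $\{\psi\ge\alpha\}$, and let $D=\mathcal D_b(\mu^*)\le2m$. With $z_a=\nabla_b\log\mu_{\Lambda_a}$, we have $\nabla_bZ_\mu=X+Y$, where
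$$X=\int_0^\alpha z_a\,2a\,da,\qquad Y=\int_\alpha^{\alpha'}z_a\,2a\,da.$$
By convexity, $e^{(X+Y)/4}-1\le\frac12(e^{X/2}-1)+\frac12(e^{Y/2}-1)$.

For $a<\alpha$, the set $\Lambda_a$ contains $\{\psi\ge\alpha\}$. Hence
$$E_\mu[c_b(e^{z_a/2}-1)]=-\tfrac12\mathcal D_b(\mu_{\Lambda_a})\le-\tfrac12D.$$
Jensen's inequality for the probability measure $2a\,da$ on $[0,1]$ gives
$$E_\mu[c_b(e^{X/2}-1)]\le-\tfrac12\alpha^2D.$$

To treat $Y$, assume $\omega>0$ and write $Y=\omega y$. We have $E_\mu e^{z_a}\le2$ for every $a$. Indeed, this expectation equals $1$ unless exactly one endpoint of $b$ lies in $\Lambda_a$. In that case the exchange either does nothing to $\Lambda_a$ or flips that endpoint, and each alternative contributes at most $1$. By Jensen's inequality, $E_\mu e^y\le2$.

The function $Y$ depends only on the sites in $\{\psi\ge\alpha\}$ and changes sign under the exchange. Pairing each configuration $\xi$ with $\xi^b$, we get
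$$E_\mu[c_b(e^{Y/2}-1)]=\sum_{\xi:\,Y(\xi)>0}c_b\Big[(\mu^*(\xi)-\mu^*(\xi^b))(1-e^{-Y/2})+\mu^*(\xi)(e^{Y/2}+e^{-Y/2}-2)\Big].$$
For the first term, use $a-a'\le2\sqrt a\,|\sqrt a-\sqrt{a'}|$, the bound $1-e^{-Y/2}\le\omega y/2$, and Cauchy–Schwarz. For the second, use $e^{Y/2}+e^{-Y/2}-2\le C\omega^2e^y$. The sum is at most $C\omega\sqrt D+C\omega^2$.

The left side of (8) is therefore at most
$$-\tfrac14\alpha^2D+C\lambda\alpha\sqrt D+C\lambda^2\le C\lambda^2.$$

**The conditioned evolution.** Let $f,g$ be strictly positive solutions on $[s,t]$ of $\dot f=N^2Lf$ and $\dot g=-N^2Lg$. Assume $g_t\le1$ and $\sum_\eta f_sg_s=1$. By symmetry of $L$, the product $\nu=fg$ is a probability at all times. With $\zeta_b=\nabla_b\log g$, every function $Z$ satisfies
$$\sum_\eta\dot\nu Z=N^2\sum_bE_\nu[c_be^{\zeta_b}\nabla_bZ].$$
Consequently,
$$-\frac{d}{dt}H_\psi(\nu)=N^2\sum_bE_\nu[c_be^{\zeta_b}\nabla_bZ_\nu],\qquad
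\frac d{dt}E_\nu\log g=N^2\sum_bE_\nu[c_b(\zeta_be^{\zeta_b}-e^{\zeta_b}+1)].$$
Use the inequality $e^\zeta z\le(\zeta e^\zeta-e^\zeta+1)+(e^z-1)$ with $z=\nabla_bZ_\nu/4$. Then apply (8) and integrate in time:
$$\tfrac14\big(H_\psi(\nu_s)-H_\psi(\nu_t)\big)\le E_{\nu_t}\log g_t-E_{\nu_s}\log g_s+C(t-s)N^2\lambda^2|\operatorname{supp}\psi|.$$
The first term on the right is nonpositive. By Jensen's inequality, $-E_{\nu_s}\log g_s\le\log\sum_\eta f_s$.

Take $g_t=\max(\mathbf 1_{\tilde U},\delta)$ and $f_s$ proportional to $\mu_s^N\mathbf 1_U+\delta$. As $\delta\to0$, the measures $\nu_s,\nu_t$ converge to the conditioned laws, and $\sum f_s\to\mathbb P(\eta_s\in U)/\pi\le1/\pi$. ∎

The cost of conditioning is $O(1)$, which is negligible compared with $N^d$. This gives an almost sure inequality in the limit.

**Corollary 8.** *Suppose $\mathcal D(\mu_s^N)$ and $\mathcal D(\mu_t^N)$ are $O(N^{d-2})$, where $s<t$. Let $(p,\tilde p)$ be a limit in law of $(p^N(\eta_s),p^N(\eta_t))$. For each $x$ and each small $\epsilon$, almost surely,*
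$$\big(S(\tilde r)-n^{-2}\tilde w^{2n}\big)^\epsilon(x)\ge\big(S(u)\big)^\epsilon(x)-C(t-s)\epsilon^{-2}.\tag{9}$$

*Proof.* Let $\mathcal U,\tilde{\mathcal U}\subset\mathcal X$ be continuity sets for the laws of $p,\tilde p$, such that $\mathcal U\times\tilde{\mathcal U}$ has positive probability. Apply Lemma 7 to their preimages under $p^N$, with $\psi(z)=\Psi((z/N-x)/\epsilon)$. Here $N^2\lambda^2|\operatorname{supp}\psi|\le CN^d\epsilon^{d-2}$.

The sets $\Lambda_a$ are discretized balls. Apply Lemma 6 to $\nu_s\le\mu_s^N/\pi$, and Lemma 5 with $A=K$ to $\nu_t$. Integrate against $2a\,da$, using Fatou's lemma and the identity $\int_0^1\mathbf 1_{\{\Psi>a\}}2a\,da=\Psi^2$. This proves (9) in conditional expectation given $\mathcal U\times\tilde{\mathcal U}$.

Finite disjoint unions of rectangles of continuity sets form an algebra that generates the Borel $\sigma$-field. Hence (9) holds almost surely. ∎

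## 6. The fluid does not jam

**Proposition 9.** *Suppose that $\mathcal D(\mu_t^N)\le MN^{d-2}$ and $\mu_t^N\Rightarrow\mathbf Q_t$ for every $t\in[0,T]$. Suppose that all the $\mathbf Q_t$ are dominated by a finite measure $\mathbf Q^*$, carried by regular states, with $\mathbf Q^*[\mathcal E]<\infty$. Then*
$$\mathbf Q_T\Big[\int u\Big]\ge\mathbf Q_0\Big[\int u\Big].$$

*Proof.* Fix $\kappa\in(0,1/2)$. Until the last step, constants may depend on $\kappa$. Choose a smooth $\beta$ with
$$\beta=0\text{ on }(-\infty,\kappa],\qquad\beta'=1\text{ on }[2\kappa,\infty),\qquad0\le\beta''\le2/\kappa.$$
On $[0,1]$ we have $0\le\beta\le1$, $|\beta(a)-a|\le2\kappa$ and $\beta'^2\le4\beta/\kappa$.

Put $\chi=(\kappa/4)^n$. Choose a continuous $\gamma:[0,1]\to[0,1]$ equal to $0$ on $[0,\chi/2]$ and to $1$ on $[\chi,1]$. The function $G(x)=\gamma(q^\epsilon(x))$ detects fluid near $x$. We follow the evolution of $\int G\,\beta(r^\epsilon)$.

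**Step 1: estimates for a regular state.** Let $g_\epsilon(x)$ be the average of $|\nabla q|$ over the ball $B(x,\epsilon)$. The Poincaré inequality gives
$$\int k_\epsilon(x-y)|q(y)-q^\epsilon(x)|\,dy\le C\epsilon g_\epsilon(x).$$

Suppose $G(x)>0$, so that $q^\epsilon(x)>\chi/2$, and put $a=q^\epsilon(x)^{1/n}$. For $y$ outside a null set independent of $x$,
$$|u(y)-a|+|r(y)-a|\le C|q(y)-q^\epsilon(x)|.$$
If $q(y)>0$, this follows from $r=u$ and $|u^n-a^n|\ge a^{n-1}|u-a|$. If $q(y)=0$, it follows from $|q(y)-q^\epsilon(x)|>\chi/2$. Averaging in $y$ gives $|r^\epsilon(x)-a|\le C\epsilon g_\epsilon(x)$. Therefore
$$|u(y)-r^\epsilon(x)|\le C\big(|q(y)-q^\epsilon(x)|+\epsilon g_\epsilon(x)\big)\qquad\text{if }G(x)>0.\tag{10}$$

Let $f=\beta$ or $f=\beta'$, and write
$$Gf(r^\epsilon)-f(u)=G\,(f(r^\epsilon)-f(u))-(1-G)f(u).$$
The first term is controlled by (10) with $y=x$. The second is nonzero only where $q>\kappa^n$ and $q^\epsilon<\chi$, so its absolute value is at most $C|q-q^\epsilon|$. Hence
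$$\|Gf(r^\epsilon)-f(u)\|_2\le C\epsilon\|\nabla q\|_2.\tag{11}$$

For fixed $\delta\in(0,1)$, let $\mathcal B=\{x:\epsilon g_\epsilon(x)>\delta\}$. We claim that, as $\epsilon\to0$,
$$\mathbf Q^*\big[|\mathcal B|\big]=o(\epsilon^2),\qquad\mathbf Q^*\big[\|F^\epsilon\|_2^2\big]=o(\epsilon^{-2}).\tag{12}$$
For the first estimate, $\epsilon^{-2}|\mathcal B|\le\delta^{-2}\int g_\epsilon^2\mathbf 1_{\{g_\epsilon>\delta/\epsilon\}}$. This tends to zero because $g_\epsilon\to|\nabla q|$ in $L^2$.

For the second, (R1) gives $\epsilon F^\epsilon=\sum_i(\epsilon\partial_ik_\epsilon)*\partial_iP_i$. These kernels have mean zero, bounded $L^1$ norm and shrinking support, so $\epsilon F^\epsilon\to0$ in $L^2$.

Both $\epsilon^{-2}|\mathcal B|$ and $\epsilon^2\|F^\epsilon\|_2^2$ are bounded by a constant times $\mathcal E$. Dominated convergence proves (12).

**Step 2: fluid outside $\mathcal B$ survives for time $\delta\epsilon^2$.** We claim that if $\delta=\delta(\kappa)$ is small, then for each $x$ and all times with $0<t-s\le\delta\epsilon^2$,
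$$\limsup_N\mathbb E\Big[\mathbf 1_{\{r_s^\epsilon(x)\ge\kappa/2\}}\big(G_s(x)-G_t(x)\big)_+\Big]\le\mathbf Q^*(x\in\mathcal B).\tag{13}$$

Pass to a subsequence that attains the upper limit and has a joint limit $(p,\tilde p)$. The integrand is upper semicontinuous and at most $1$. So it suffices to show that, almost surely, the conditions
$$r^\epsilon(x)\ge\kappa/2,\qquad G(x)>0,\qquad x\notin\mathcal B$$
on $p$ imply $\tilde G(x)=1$.

By (5), $|\tilde r^\epsilon(x)-r^\epsilon(x)|\le C\delta$. Under the stated conditions, (10) gives
$$\int k_\epsilon(x-y)|u(y)-r^\epsilon(x)|\,dy\le C\delta.$$
The function $S$ is concave and $\frac12$-Hölder. So (9) and Jensen's inequality yield
$$n^{-2}\big(\tilde w^\epsilon(x)\big)^{2n}\le S(\tilde r^\epsilon(x))-\big(S(u)\big)^\epsilon(x)+C\delta\le C\sqrt\delta.$$
Choose $\delta$ so small that this forces $\tilde w^\epsilon(x)\le\kappa/8$, and that $\delta\epsilon^2\sup|F^\epsilon|\le\kappa/8$. Then $\tilde u^\epsilon(x)\ge\kappa/4$. Hence $\tilde q^\epsilon(x)\ge(\tilde u^\epsilon(x))^n\ge\chi$, and $\tilde G(x)=1$. This proves (13).

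**Step 3: summation over time steps.** Divide $[0,T]$ into intervals of equal length $\tau\in[\delta\epsilon^2/2,\delta\epsilon^2]$. Fix $x$ and one such interval $[t_0,t_1]$. Abbreviate $\beta_s=\beta(r_s^\epsilon(x))$, $\beta'_s=\beta'(r_s^\epsilon(x))$, $F_s=F_s^\epsilon(x)$ and $G_s=G_s(x)$. In the next computation, time integrals are over $[t_0,t_1]$, and we omit errors that vanish in $L^1(\mathbb P)$ as $N\to\infty$.

By (5),
$$\begin{aligned}
G_{t_1}\beta_{t_1}-G_{t_0}\beta_{t_0}&=\beta_{t_1}(G_{t_1}-G_{t_0})+\int G_{t_0}\beta_s'F_s\,ds\\
&\ge\int G_s\beta'_sF_s\,ds+\frac1\tau\int\Big[\beta_{t_1}(G_{t_1}-G_{t_0})-\tau|G_s-G_{t_0}|\,\beta'_s|F_s|\Big]ds.
\end{aligned}$$
We have $\beta'_s\le C\sqrt{\beta_{t_1}}+C\int|F|$. By Young's inequality,
$$\tau|G_s-G_{t_0}|\,\beta'_s|F_s|\le\beta_{t_1}|G_s-G_{t_0}|+C\tau^2F_s^2+C\tau|F_s|\int|F|.$$
Also,
$$G_{t_1}-G_{t_0}-|G_s-G_{t_0}|\ge-(G_s-G_{t_1})_+-2(G_{t_0}-G_s)_+.$$
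Combining these inequalities and using $(\int|F|)^2\le\tau\int F^2$, we get
$$G_{t_1}\beta_{t_1}-G_{t_0}\beta_{t_0}\ge\int G_s\beta_s'F_s\,ds-C\tau\int F_s^2\,ds-\frac{\beta_{t_1}}\tau\int\Big[(G_s-G_{t_1})_++2(G_{t_0}-G_s)_+\Big]ds.$$

Outside an event of vanishing probability, $\beta_{t_1}>0$ implies $r_s^\epsilon(x)\ge\kappa/2$ throughout the interval. Thus (13) applies to the last term. Take expectations, integrate in $x$, sum over the $T/\tau$ intervals, and let $N\to\infty$. We obtain
$$\begin{aligned}
(\mathbf Q_T-\mathbf Q_0)\Big[\int G\beta(r^\epsilon)\Big]\ge{}&\int_0^T\mathbf Q_s\Big[\int G\beta'(r^\epsilon)F^\epsilon\Big]ds\\
&-CT\tau\,\mathbf Q^*\big[\|F^\epsilon\|_2^2\big]-\frac{3T}\tau\,\mathbf Q^*\big[|\mathcal B|\big].
\end{aligned}\tag{14}$$

**Step 4: the limits $\epsilon\to0$ and $\kappa\to0$.** By (12), the last two terms of (14) vanish as $\epsilon\to0$. By (11), (12) and Cauchy–Schwarz, we may replace $G\beta(r^\epsilon)$ by $\beta(u)$ and $G\beta'(r^\epsilon)$ by $\beta'(u)$.

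The function $\beta'(u)=\beta'(q^{1/n})$ is a smooth function of $q$. It therefore lies in $H^1$, with gradient bounded by $C|\nabla q|$. Integrating by parts and letting $\epsilon\to0$ gives
$$(\mathbf Q_T-\mathbf Q_0)\Big[\int\beta(u)\Big]\ge-\int_0^T\mathbf Q_s\Big[\sum_i\int\partial_i(\beta'(u))\,\partial_iP_i\Big]ds.\tag{15}$$

The innermost integrand vanishes on $\{u=0\}$. On $\{u>0\}$, property (R3) gives $u=v_i^{2/m}$, where $v_i=\sqrt{P_i}$. Two functions with $i$-th partial derivatives in $L^2$ have equal derivatives a.e. on the set where they coincide. Apply this to $\beta'(u)$ and $\beta'(v_i^{2/m})$. We obtain
$$\partial_i(\beta'(u))\,\partial_iP_i=\frac4m\,u\beta''(u)(\partial_iv_i)^2\le8\cdot\mathbf 1_{\{\kappa\le u\le2\kappa\}}(\partial_iv_i)^2.$$
Since $\mathbf Q^*[\mathcal E]<\infty$, the right side of (15) tends to zero as $\kappa\to0$. The left side tends to $(\mathbf Q_T-\mathbf Q_0)[\int u]$. ∎

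## 7. Proof of Theorem 1

It suffices to show that every subsequence has a further subsequence along which the conclusions hold. By compactness, we may assume that the measures $dt\otimes\operatorname{Law}(p^N(\eta_t))$ converge on bounded time intervals to a measure $dt\,\mathbf P_t$.

For $\theta>0$, put
$$\bar\mu_t^N=\frac1\theta\int_t^{t+\theta}\mu_s^N\,ds,\qquad\mathbf Q_t^\theta=\frac1\theta\int_t^{t+\theta}\mathbf P_s\,ds.$$
Then $\bar\mu_t^N$ is the law at time $t$ of the process started from $\bar\mu_0^N$, and $\bar\mu_t^N\Rightarrow\mathbf Q_t^\theta$. By (3) and convexity, $\mathcal D(\bar\mu_t^N)\le N^{d-2}/\theta$. Lemma 4 shows that $\mathbf P_t$ is carried by regular states for a.e. $t$, and that $\int_0^\infty\mathbf P_t[\mathcal E]\,dt\le C$.

Proposition 9 applies with $\mathbf Q^*=\theta^{-1}\int_0^{T+\theta}\mathbf P_s\,ds$. Since $\int r$ is conserved, it gives
$$\mathbf Q_t^\theta\Big[\int w\Big]\le\mathbf Q_0^\theta\Big[\int w\Big]=:W(\theta)\qquad(t\ge0).$$
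Summing over $t=0,\theta,2\theta,\dots$, we get
$$\int_0^T\mathbf P_t\Big[\int w\Big]dt\le(T+\theta)W(\theta).\tag{16}$$

### 7.1 There is no jammed mass at time $0+$

We show that each of (A)–(D) implies $\liminf_{\theta\to0}W(\theta)=0$. Write $\mathbf Q^\theta=\mathbf Q_0^\theta$. By (4), $\mathbf Q^\theta$-almost surely,
$$\|r^\epsilon-\rho_0^\epsilon\|_\infty\le C\theta/\epsilon^2.$$
In particular, $r\to\rho_0$ weakly, in probability, as $\theta\to0$.

Moreover $\theta\,\mathbf Q^\theta[\mathcal E]=\int_0^\theta\mathbf P_t[\mathcal E]\,dt\to0$. We can therefore choose $\epsilon=\epsilon(\theta)\to0$ with
$$\theta/\epsilon^2\to0,\qquad\epsilon^2\,\mathbf Q^\theta[\mathcal E]\to0.$$
The inequality $|u(x)-u(y)|\le|q(x)-q(y)|^{1/n}$ gives $\|u-u^\epsilon\|_1\le(\epsilon\|\nabla q\|_2)^{1/n}$. Hence the function
$$\mathcal R=|u-u^\epsilon|+|r^\epsilon-\rho_0|$$
satisfies $\mathbf Q^\theta[\|\mathcal R\|_1]\to0$. Mollifying $u\le r\le u+\rho_c$ gives
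$$u-\mathcal R\le\rho_0\le u+\rho_c+\mathcal R.\tag{17}$$

**Case (A).** Concavity and monotonicity of entropy give $H(\bar\mu_0^N)\ge H(\mu_0^N)$. By Lemma 5 with $A=K$ and Jensen's inequality,
$$n^{-2}\,\mathbf Q^\theta\Big[\int w^{2n}\Big]\le\mathbf Q^\theta\Big[\int S(r^\epsilon)\Big]-\int S(\rho_0)\longrightarrow0.$$

**Case (B).** On $\{u=0\}$, (17) gives $(\rho_0-\rho_c)_+\le\mathcal R$. So the expected measure of $\{u=0\}\cap\{\rho_0>\rho_c\}$ tends to zero. On the rest of the torus $\rho_0=0$ a.e. or $w=0$, and $\mathbf Q^\theta[\int_{\{\rho_0=0\}}r]\to0$ by weak convergence. Thus $W(\theta)\to0$.

**Case (D).** By (17), $\mathbf Q^\theta[\int(u^n-\rho_0^n)_+]\to0$. By (D), $\limsup_{\theta\to0}\mathbf Q^\theta[\int u^n]\ge\int\rho_0^n$. Hence $\mathbf Q^\theta[\int|u^n-\rho_0^n|]\to0$ along a sequence $\theta\to0$. Along that sequence, $W(\theta)=\int\rho_0-\mathbf Q^\theta[\int u]\to0$.

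**Case (C).** In this case $\epsilon$ is again a free parameter. Since $d=1$, we have $P_1=q=u^m$, and $v=\sqrt q\in H^1$ is continuous.

Let $I$ be a compact interval inside a component of $\{\rho_0>0\}$. Take it large enough to contain an interval $J$ on which $\inf\rho_0>\rho_c$. Choose a smooth $\phi\ge0$, equal to $1$ on $I$ and supported in that component. Choose $\kappa\in(0,\rho_c)$ such that $\rho_0\ge2\kappa$ near $\operatorname{supp}\phi$. We first prove
$$\mathbf Q^\theta\big[|\{r\le\kappa\}\cap I|\big]\le C\theta,\tag{18}$$
with $C$ depending on $\phi$ and $\kappa$.

Let $f(a)=(2\kappa-a)_+^3$. For small $\epsilon$ we have $\phi f(\rho_0^\epsilon)=0$. Averaging (5) over $t\in[0,\theta]$ gives
$$\mathbf Q^\theta\Big[\int\phi f(r^\epsilon)\Big]=-\int_0^\theta\Big(1-\frac s\theta\Big)\mathbf P_s\Big[\int\phi f''(r^\epsilon)(r^\epsilon)'(q^\epsilon)'+\int\phi'f'(r^\epsilon)(q^\epsilon)'\Big]ds.\tag{19}$$

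On $[x-\epsilon,x+\epsilon]$, let $v^*$ be the maximum of $v$, and let $e_\epsilon(x)$ be the average of $|v'|^2$. On this interval,
$$v^*\operatorname{osc}r\le C\operatorname{osc}v\le C\epsilon\sqrt{e_\epsilon(x)},$$
where $\operatorname{osc}$ denotes essential oscillation. The first inequality is immediate if $\operatorname{osc}v\ge v^*/2$. Otherwise $v>v^*/2$ on the interval, and it follows from $r=v^{2/m}$.

Since $|(r^\epsilon)'|\le C\epsilon^{-1}\operatorname{osc}r$ and $|(q^\epsilon)'|\le Cv^*\sqrt{e_\epsilon}$, we conclude that
$$|(r^\epsilon)'(q^\epsilon)'|\le Ce_\epsilon.$$
Now $e_\epsilon\to|v'|^2$ a.e. and in $L^1$, and $v'=0$ a.e. on $\{q=0\}$. On the open set $\{q>0\}$, the product $(r^\epsilon)'(q^\epsilon)'$ converges a.e. to $u'q'\ge0$. So its negative part tends to zero in $L^1$.

The second spatial integral in (19) converges to
$$\int\phi'f'(q^{1/m})q'=-\int\phi''\,\Gamma(q),\qquad\Gamma(a)=\int_0^af'(y^{1/m})\,dy,$$
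which is bounded by a deterministic constant. Both spatial integrals are dominated by $C(1+\mathcal E)$. Letting $\epsilon\to0$ in (19) gives $\mathbf Q^\theta[\int\phi f(r)]\le C\theta$, which implies (18).

With probability tending to one as $\theta\to0$, the average of $r$ on $J$ exceeds $\rho_c$. By (R2), $u>\kappa$ then holds somewhere in $J$. Suppose that $u$ also vanishes somewhere in $I$. Then $v$ passes between $0$ and $\kappa^{m/2}$ on a subinterval of $I$ where $0<r=u<\kappa$. Hence
$$\kappa^{m/2}\le|\{r\le\kappa\}\cap I|^{1/2}\,\|v'\|_2.$$
By (18), Markov's inequality and Cauchy–Schwarz, this has probability at most $C(\theta\,\mathbf Q^\theta[\mathcal E])^{1/2}$, which tends to zero.

Therefore $\mathbf Q^\theta[\int_Iw]\to0$. Finitely many such intervals carry all but an arbitrarily small part of the mass of $\rho_0$. Since $w\le r$ and $r\to\rho_0$ weakly, $W(\theta)\to0$.

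### 7.2 Convergence of the density

By (16) and §7.1, $w=0$ holds $\mathbf P_t$-a.s. for a.e. $t$. On $\{q=0\}$ we then have $0\le p_A\le r=0$. Together with (R3), this shows that $p_\varphi=\bar\varphi(r)$ for every local $\varphi$. Consequently, for continuous $\phi$,
$$\lim_{\epsilon\to0}\lim_{N\to\infty}\int_0^T\mathbb E\big|\langle p^N_\varphi(\eta_s)-\bar\varphi(r_s^\epsilon),\phi\rangle\big|\,ds=0.\tag{20}$$

By (4), the paths $t\mapsto r_t$ are tight for the weak topology, and their limit points are weakly continuous. Since $\bar h_i(a)=a^m$, (4) and (20) show that every limit point solves (1). By uniqueness, $r_t\to\rho_t$ weakly, uniformly on $[0,T]$, in probability. Applying (20) with $\varphi=\eta[K]$ now gives
$$\int_0^T\mathbb E\Big|\int q_s-\int\rho_s^n\Big|\,ds\longrightarrow0.\tag{21}$$

### 7.3 Local equilibrium at a fixed time

Fix $0<\theta<t$. By (3) and (21), there are times $s_N\in[t-\theta,t]$ with
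$$\mathcal D(\mu^N_{s_N})\le2N^{d-2}/\theta,\qquad\mathbb E\Big|\int q_{s_N}-\int\rho_{s_N}^n\Big|\to0.$$
Along any further subsequence with $s_N\to s$ and $\mu^N_{s_N}\Rightarrow\mathbf P$, the limit state is regular and satisfies $r=\rho_s$ and $\int u^n=\int\rho_s^n$. Since $u\le r$, it follows that $u=\rho_s$. Lemma 6 and monotonicity of entropy give
$$\liminf_NN^{-d}H(\mu_t^N)\ge\inf_{s\in[t-\theta,t]}\int S(\rho_s).$$
By $L^1$ continuity, the right side tends to $\int S(\rho_t)$ as $\theta\to0$.

Now suppose $\mu_t^N\Rightarrow\mathbf P$ along a further subsequence. Then $r=\rho_t$ almost surely, and Lemma 5 gives, for every $A$,
$$\int S(\rho_t)\le\liminf_N\frac{H(\mu_t^N)}{N^d}\le\limsup_N\frac{H(\mu_t^N)}{N^d}\le\int S(\rho_t)-|A|^{-2}\,\mathbf P\Big[\int(p_A-\rho_t^{|A|})^2\Big].$$
So the entropy converges to $\int S(\rho_t)$, and $p_A=\rho_t^{|A|}$ almost surely for all $A$. This proves (2).

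Finally, suppose (2) holds for all $t>0$. By dominated convergence, the inner limit in (D) equals $\theta^{-1}\int_0^\theta\!\int\rho_s^n\,ds$. This tends to $\int\rho_0^n$, so (D) holds. ∎

## 8. Proof of Proposition 2

Let $Z\subset\{0,\dots,N-1\}$ consist of $N-1$ and the sites congruent to $0$ or $1$ modulo $m+1$. Every window of $\mathbb T_N$ contains at least two points of $Z$. Hence a window of $\mathbb T_N^d$ that meets $Z^d$ meets it at least twice. A particle can jump only inside a window with exactly one empty site. So if $Z^d$ is initially empty, it stays empty.

The complement of $Z^d$ has asymptotic density $\rho_c$. Fill each of its sites independently, with probability equal to the average of $\rho_0/\rho_c$ over the corresponding cell. These laws are associated with $\rho_0$. Every translate of $K$ meets $Z^d$, so $\eta_t[K+z]=0$ for all $t$ and $z$. Since $\int\rho_t^n>0$, (2) fails.

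For the second assertion, enlarge $Z$ by independent sampling to a set $Z'$ with density profile
$$(1-\rho_0(x_1))\Big(\frac{m+1}2\Big)^{d-1}\in\Big[\frac2{m+1},1\Big].$$
Let the empty sites be exactly $Z'\times Z^{d-1}$. These laws are associated with $\rho_0$. Every window has either no empty site or at least two, so no particle ever moves. ∎
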